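# Absence of ballistic spreading in the strongly disordered nonlinear Klein–Gordon lattice

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the long-time spreading of energy in the one-dimensional disordered Klein–Gordon (DKG) lattice with quartic nonlinearity. Simulations of this model show persistent chaos and slow spreading. To our knowledge, however, the only bound on the second moment $m_2(t)$ proved for all times and general localized excitations is the ballistic one, $m_2(t)=O(t^2)$. We prove that, for any given energy bound and sufficiently strong disorder, $m_2(t)=o(t^2)$ for almost every disorder realization. The result holds simultaneously for all initial conditions of finite second moment below that energy, regular or chaotic, and does not assume that the wave packet becomes dilute. We first show that ballistic transport would produce a packet which crosses the random lattice without radiating. We then prove that no such packet exists.

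## 1 Introduction

In a linear disordered chain, Anderson localization keeps an excitation near its initial position. Nonlinearity couples the normal modes, and simulations then show subdiffusive spreading [Pikovsky and Shepelyansky 2008; Flach et al. 2009]. Senyange [2021] followed the DKG chain up to times of order $10^9$. He found $m_2\propto t^{1/3}$ in the weak chaos regime and a transient $m_2\propto t^{1/2}$ in the strong chaos regime. The finite time Lyapunov exponents decayed as $t^{-0.25}$ and $t^{-0.32}$, with no crossover to regular motion.

The rigorous results, several of which concern the related Schrödinger chain, are of four kinds.

- **Special solutions** remain localized forever [Fröhlich et al. 1986].
- **General solutions** remain localized for long but finite times [Wang and Zhang 2009; Cong et al. 2021]. Most recently, Mi et al. [2026] bounded the second moment up to times $\exp(c|\ln\epsilon|^2/\ln|\ln\epsilon|)$, where $\epsilon$ measures the hopping and the nonlinearity.
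- **Spatially decaying nonlinearities** allow a power law bound for all times [Bourgain and Wang 2007]. Removal of the decay assumption was announced in a preprint [Cong and Shi 2020], whose current version we could not consult. Mi et al. [2026] describe that problem as open.
- **The maximal site energy** decays more slowly than any power of time in chains without harmonic coupling [De Roeck et al. 2025].

The last work is the closest to ours, as it treats infinite times at fixed energy. Its authors also identify the obstacle to bounding $m_2$: a packet might travel without becoming dilute. Its nonlinearity would then never weaken, and a normal form estimate would only show that its speed is small.

This leaves two questions. Can a concentrated, possibly chaotic, packet move through a random chain forever at a nonzero speed? Is the spreading of every packet slower than ballistic? We answer both for the DKG model of Senyange [2021] at strong disorder. We do not establish the numerically observed exponents.

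Several ideas are borrowed. The linear prototype of our theorem is due to Simon [1990]. The reduction to a non-radiating solution follows the strategy of Martel and Merle [2000], and the incompatibility of such a solution with randomness is analogous to Kotani's theorem [Kotani 1984]. We also use fractional moments [Aizenman and Molchanov 1993], a covering argument of the type introduced by Mallet-Paret [1976], and overconvergence in the manner of Walsh and Gonchar [Gonchar 1975]. All the versions we need are proved below.

The work is organised as follows. Section 2 presents the model, the theorem and the linear estimates. Section 3 constructs a travelling packet from a ballistic solution. Section 4 studies its response to local changes of the disorder, and Section 5 shows that it cannot exist. Section 6 summarizes our results.

## 2 Disordered lattices

In Section 2.1 we state the main result, and in Section 2.2 we collect the required properties of the linear model.

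### 2.1 The DKG model and measures of spreading

The Hamiltonian is $H=\sum_{x\in\mathbb Z}h_x$, where

$$h_x=\frac{p_x^2}{2}+\frac{\varepsilon_xq_x^2}{2}+\frac{(q_{x+1}-q_x)^2+(q_x-q_{x-1})^2}{4W}+\frac{q_x^4}{4}.$$

The $\varepsilon_x$ are independent and uniform on $[1/2,3/2]$, with joint law $\mathbb P$. The equations of motion are

$$\ddot q+Aq+q^3=0,\qquad (Aq)_x=\varepsilon_xq_x+W^{-1}(2q_x-q_{x+1}-q_{x-1}).\tag{1}$$

Finite energy solutions exist for all times. Their second moment is $m_2=H^{-1}\sum_x(x-\bar x)^2h_x$, where $\bar x=H^{-1}\sum_xxh_x$.

**Theorem 1.** *There is an absolute constant $W_0$ with the following property. Let $E\ge1$ and $W\ge W_0E^{100}$. For almost every $\varepsilon$, every solution of (1) with $0<H\le E$ satisfies*

$$\lim_{t\to\infty}\sum_{|x|\ge ct}h_x(t)=0\qquad\text{for every }c>0.\tag{2}$$

*If also $\sum_xx^2h_x(0)<\infty$, then $m_2(t)/t^2\to0$.*

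Throughout, $\Gamma=\ln W$ and $N_0^2=C_0E$, where the absolute constant $C_0\ge100$ is fixed in Section 5.3. We take $W_0$ large, so that in particular

$$36N_0^2+3\le W^{0.01}.\tag{3}$$

The spectra of $A$ and of its restrictions $A_I$ to intervals then lie in $\Sigma=[1/2,2]$. Unless called absolute, constants may depend on $W$, $E$ and objects already fixed. We write $y_+=\max(y,0)$, and $\|\cdot\|$ for the $\ell^2$ or operator norm.

It is convenient to use the variables

$$Z_x=\left(p_x,\ \sqrt{\varepsilon_x}\,q_x,\ \frac{q_{x+1}-q_x}{\sqrt W},\ \frac{q_x^2}{\sqrt2}\right),\qquad \|Z\|^2=2H.$$

Denote the middle two components by $Vq$, so that $V^*V=A$. Then $\dot Z=(\mathcal A+\mathcal B(t))Z$, where

$$\mathcal A(p,r,s)=(-V^*r,Vp,0),\qquad \mathcal B(t)(p,r,s)=\sqrt2\,q(t)\,(-s,0,p).$$

Both operators are skew-symmetric, and $\mathcal B$ acts site by site.

Let $U(t,s)$ be the propagator of $\mathcal A$ plus any bounded on-site skew-symmetric term. It is orthogonal. Conjugation by an exponential weight of slope at most $k$ gives its generator a symmetric part of norm at most $W^{-1/2}\sinh k$. Hence

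$$\|1_IU(t,s)1_J\|\le\exp\left(W^{-1/2}|t-s|\sinh k-k\operatorname{dist}(I,J)\right).\tag{4}$$

This reduces Theorem 1 to (2). Indeed, for $R\ge t$ it gives

$$\|1_{|x|\ge R}Z(t)\|\le\|1_{|x|\ge R/2}Z(0)\|+Ce^{-R/4}.$$

If the initial second moment is finite, summation by parts yields $\sum_{|x|\ge t}x^2h_x(t)\to0$. Then (2) gives $\limsup m_2/t^2\le c^2$ for every $c>0$.

### 2.2 The linear model

For $z\notin\Sigma$ let $G=(A-z)^{-1}$. Let $\varphi$ and $\psi$ be the solutions of $Au=zu$ which are square summable at $-\infty$ and $+\infty$ respectively, with $\varphi_0=\psi_0=1$. Let $P$ be the solution with $P_0=0$ and $P_1=1$. We use the standard identities

$$\begin{aligned}
G(x,y)&=G(0,0)\varphi_x\psi_y\quad(x\le y),& W\varphi_y/\varphi_{y+1}&=(A_{(-\infty,y]}-z)^{-1}(y,y),\\
P_y&=W^{y-1}\det(A_{[1,y-1]}-z),& WP_y\psi_y&=(A_{[1,\infty)}-z)^{-1}(y,y),
\end{aligned}\tag{5}$$

where $y\ge1$ in the second line.

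A diagonal resolvent element is an average of $(s-z)^{-1}$ over $s\in\Sigma$, so it is bounded and bounded away from zero. Therefore

$$|\varphi_y|\asymp|\varphi_{y+1}|\asymp|P_y|\asymp|\psi_y|^{-1}\qquad(y\ge1),\tag{6}$$

uniformly in $y$ and $\varepsilon$, and locally uniformly in $z$. For $|z|\ge100$ these diagonal elements have modulus within a factor $2$ of $|z|^{-1}$, and the recurrence gives

$$W(|z|-3)\le|\varphi_{y+1}/\varphi_y|,\ |\psi_y/\psi_{y+1}|\le W(|z|+3).\tag{7}$$

We express localization through a weight which is almost flat in the rare regions where localization is poor.

**Lemma 1.** *For every $\eta>0$ there are constants $C_\eta,c_\eta>0$ and, almost surely, a function $\rho$ with*

$$\rho(0)=0,\qquad c_\eta\le\rho(x+1)-\rho(x)\le\Gamma,\qquad\lim_{|x|\to\infty}\rho(x)/x=0.98\Gamma,$$

*such that*

$$\|e^{\tilde\rho}e^{t\mathcal A}e^{-\tilde\rho}\|\le C_\eta e^{\eta|t|}\tag{8}$$

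*whenever $|\tilde\rho(x+1)-\tilde\rho(x)|\le\rho(x+1)-\rho(x)$ for all $x$.*

*Proof.* For $x\le y$,

$$G(x,y)=G(x,x)\prod_{j=x+1}^yW^{-1}(A_{[j,\infty)}-z)^{-1}(j,j).$$

The resolvent element at $j$ has the form $(\varepsilon_j-\zeta)^{-1}$, where neither $\zeta$ nor the later factors involve $\varepsilon_j$. Integrating successively over $\varepsilon_x,\dots,\varepsilon_y$ gives, for large $W$,

$$\mathbb E|G(x,y)|^{0.999}\le Ce^{-0.995\Gamma|x-y|}.$$

The blocks of $e^{t\mathcal A}$ are formed from $V$, $V^*$ and the functions $\cos t\sqrt A$, $A^{-1/2}\sin t\sqrt A$ and $A^{-1}(\cos t\sqrt A-1)$. Represent these by Cauchy integrals at distance $1/T$ from $\Sigma$, where $|G(x,y)|\le T|G(x,y)|^{0.999}$. It follows that

$$b_x=\sup_{y,\ |t|\le T}e^{0.993\Gamma|x-y|}|e^{t\mathcal A}(x,y)|$$

has mean at most $CT$.

Call $x$ bad if $b_x>T^3$, and put $R=T^{3/2}$. Give $\rho$ the increment $1/R$ within distance $R$ of a bad site, and $0.99\Gamma$ elsewhere. The first case has density $O(T^{-1/2})$. For large $T$ the mean slope thus exceeds $0.98\Gamma$, and we scale $\rho$ down to that slope.

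Consider the $(x,y)$ entry of the operator in (8) for $|t|\le T$. If $x$ is not bad, it is at most $T^3e^{-0.003\Gamma|x-y|}$. If $x$ is bad, it is at most $e$ for $|x-y|\le R$. Beyond that distance it is at most $e^{-\Gamma|x-y|/2}$, by (4) with $k=2\Gamma$. Schur's test bounds the norm by $CT^3$. Choose $T$ with $CT^3\le e^{\eta T}$ and iterate. ∎

Given $\eta$, call $(x,t)$ *active* if $|q_x(t)|\ge\eta/(2C_\eta)$. Let $X(t)$ be the rightmost active site, or $-\infty$ if there is none.

If $\mathcal B$ is kept only at inactive points, the resulting propagator is orthogonal. By Gronwall's inequality it also satisfies (8) with $2\eta$ in place of $\eta$. Apply Duhamel's formula to the active part of $\mathcal B$, and split $Z(s)$ at any site $x_0$. For $s<t$ we obtain

$$\|1_{\ge x}Z(t)\|\le\|1_{>x_0}Z(s)\|+Ce^{2\eta(t-s)+\rho(x_0)-\rho(x)}+C\int_s^te^{2\eta(t-t')+\rho(X(t'))-\rho(x)}\,dt'.\tag{9}$$

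The same estimate holds with space, time or both reversed.

## 3 Stationary travelling packets

We now show that a failure of (2) produces a statistically stationary moving packet (Section 3.1), and that this packet has exponential tails (Section 3.2).

### 3.1 Construction of the packet

Let $\mathcal X$ consist of triples $(\varepsilon,u,d)$, where $u=(q,p)$ has energy at most $E$ and $d\in[0,\infty]^{\mathbb Z}$. It is compact in the product topology. The flow is continuous in this topology, by the Arzelà–Ascoli theorem and the uniqueness of bounded solutions.

When $d_0<\infty$, let $\mathcal T$ evolve $u$ for time $d_0$ and then shift all three sequences by one site. A *stationary travelling packet* is an ergodic $\mathcal T$-invariant probability measure $\nu$ under which $\varepsilon$ has law $\mathbb P$, $u\ne0$ almost surely, and $d_0$ has finite mean.

**Lemma 2.** *If no stationary travelling packet exists, then for almost every $\varepsilon$ all solutions with $H\le E$ satisfy (2).*

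*Proof.* Fix $\varepsilon$ for which Lemma 1 holds for all rational $\eta$, and whose shifts equidistribute according to $\mathbb P$ in both directions. Suppose that (2) fails. Up to reflection, there are $c>0$ and $T_n\to\infty$ with $\|1_{\ge cT_n}Z(T_n)\|\ge c$.

Take $\eta\le c\Gamma/6$. Choose $x_0\ge0$ such that $\|1_{>x_0}Z(0)\|$ is less than both $c/2$ and a quarter of the activity threshold. Define

$$\Phi(t)=\max\left(\{\rho(x_0)\}\cup\{\rho(y)-3\eta t':(y,t')\text{ active},\ 0\le t'\le t\}\right).$$

The maximum exists because the active set is compact on bounded time intervals.

For $s=0$, the last two terms of (9) are at most $C\exp(3\eta t-\rho(x)+\Phi(t-))$. Applying this at active points shows that the jumps of $\Phi$ are bounded by a constant $C'$. Applying it at $(\lceil cT_n\rceil,T_n)$ gives $\Phi(T_n)\ge0.4c\Gamma T_n$ for large $n$.

Let $s_i$ be the first time at which $\Phi\ge\Phi(0)+i(C'+1)$, for $1\le i\le k=\lfloor c'T_n\rfloor$ with $c'$ small. The maximum defining $\Phi(s_i)$ is attained at an active point $(y_i,s_i)$. Since $\rho(y_i)=\Phi(s_i)+3\eta s_i$, we have

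$$s_1<\dots<s_k\le T_n,\qquad 0=:y_0<y_1<\dots<y_k\le CT_n.$$

Put $t_x=s_i$ for $y_{i-1}<x\le y_i$, extend $t_x$ by constants on both sides, and set $d_x=t_{x+1}-t_x$. The triples $(\varepsilon,u(t_x),d)$ shifted by $x$, for $1\le x\le y_k$, form an orbit segment of $\mathcal T$. Take a weak limit of their empirical measures.

In this limit $d_0$ has finite mean, because $\sum_xd_x\le T_n\le Cy_k$. The limit is invariant, because $\mathcal T$ is continuous where $d_0<\infty$. Its disorder marginal is $\mathbb P$. The closed event that $(0,0)$ is active has probability at least $\liminf k/y_k>0$.

Since $\mathbb P$ is ergodic, almost every ergodic component has the same marginal. A component with $u\ne0$ and finite mean $d_0$ is a stationary travelling packet. ∎

From now on we assume that such a $\nu$ exists, and derive a contradiction. Define $t_0=0$ and $t_{x+1}-t_x=d_x$, so that

$$(q_y\circ\mathcal T^x)(t)=q_{x+y}(t_x+t).\tag{10}$$

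The mean of $d_0$ is positive. Otherwise $|Z_x(0)|$ would be a stationary, square summable sequence, and would vanish. Denote the mean by $1/v$. Then $t_x=x/v+o(|x|)$ almost surely. We write $\tau=vt$.

### 3.2 Exponential tails

**Lemma 3.** *We have $v\le2W^{-1/2}$. Almost surely, for every $\theta>0$ there is $K$ such that*

$$|Z_y(t)|\le Ke^{-0.97\Gamma|y-\tau|+\theta|\tau|}\qquad(y\in\mathbb Z,\ t\in\mathbb R).\tag{11}$$

*Proof.* Given $\delta>0$, choose $\ell$ such that the event $\|1_{|y|>\ell}Z(0)\|\le\delta$ has positive probability. By the ergodic theorem, the indices $x$ at which $\mathcal T^x$ visits this event have gaps $o(|x|)$. For each $t$ we can therefore find such an index with $x=\tau+o(|t|)$ and $t_x=t+o(|t|)$.

Applying (4) between $t_x$ and $t$, and then letting $\delta\to0$, gives

$$\|1_{|y-\tau|>c|t|}Z(t)\|\to0\quad(|t|\to\infty)\qquad\text{for every }c>0.$$

Together with (4) for $k=1$, this proves $v\le2W^{-1/2}$. It also places all active sites within $o(|t|)$ of $\tau$.

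Now use (9) with $\eta=\Gamma v/4$ and $x_0=\lfloor3vs/4\rfloor$, and let $s\to-\infty$. The first two terms tend to zero. For any $\theta'>0$, the integral is at most

$$K\exp\left(-0.98\Gamma(x-\tau)+\theta'(|x|+|\tau|)\right).$$

This proves (11) ahead of the packet. The reversed form of (9), with $s\to+\infty$, proves it behind the packet. ∎

In particular $2\Gamma v\le1$. We use the Fourier transform $\hat q_y(\omega)=\int q_y(t)e^{i\omega t}dt$, write $n=q^3$, and evaluate $G,\varphi,\psi,P$ at $z=\omega^2$.

By (11), for $k=1,3$ and uniformly in $|\mu|\le0.96k\Gamma v$,

$$\|e^{-\mu t}q_y^k\|_{L^1}+\|e^{-\mu t}q_y^k\|_{L^2}\le Ce^{-\mu y/v+o(|y|)}.\tag{12}$$

Thus $\hat q_y$ is holomorphic for $|\operatorname{Im}\omega|<0.96\Gamma v$, and $(A-\omega^2)\hat q=-\hat n$. Solving this equation on the right half-line, for $\operatorname{Im}\omega>0$, gives

$$\hat q_x=\psi_x\hat q_0+k_x\quad(x\ge1),\qquad k=-(A_{[1,\infty)}-\omega^2)^{-1}\hat n.\tag{13}$$

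The functions $k_x$ are holomorphic in the larger strip $0<\operatorname{Im}\omega<2\Gamma v$.

## 4 Response to changes of the disorder

Non-radiating packets now exist for almost every disorder realization, but because of chaos they need not depend continuously on it. Section 4.1 overcomes this by counting trajectories. Sections 4.2 and 4.3 derive the consequences for the front of the packet.

### 4.1 Nearby packets in different realizations

**Lemma 4.** *For every $\sigma>0$ there is $m$ such that, for $\nu$-almost every $(\varepsilon,q)$ and all large integers $Y$, there is a realization $\varepsilon'$ with a solution $q'$ having the following properties. Put $r=e^{-Y}$, $f=\varepsilon'-\varepsilon$ and $w=q'-q$.*

1. *The vector $f$ is supported in $S=\{1,\dots,m\}$, and $re^{-\sigma Y}\le|f|_\infty\le r$.*
2. *The solution $q'$ obeys (11) with $\theta=0.01\Gamma$ and $K$ independent of $Y$.*
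3. *For $0\le\pm\tau\le2Y$,*
$$\|e^{\Gamma(\pm y)_+/2}(w,\dot w)(t)\|\le Yre^{-0.9\Gamma|\tau|}.\tag{14}$$

*Proof.* Take $\eta=\Gamma v/100$. There are $K$ and a compact set $\mathcal K$ of pairs $(\varepsilon,u)$, of probability arbitrarily close to one, on which (11) holds with $\theta=0.01\Gamma$ and

$$|\rho(x)-0.98\Gamma x|\le0.01\Gamma|x|+K.$$

We find $q'$ within $\mathcal K$, with $m$ independent of $\mathcal K$.

Fix the disorder outside $S$, and restrict its values on $S$ to a cube of side $r$. Among the corresponding elements of $\mathcal K$, choose one realization $\varepsilon^0$, with operator $A^0$ and weight $\rho$. Set

$$\tilde\rho(y)=\min\{\rho(y_+),\ 2\rho(10Y)-\rho(y_+)\},$$

and measure differences of solutions by $\|e^{\tilde\rho}(w,\dot w)\|$. The difference of any two of these solutions satisfies

$$\ddot w+A^0w=-(q'^3-q^3)-F,\qquad\|e^{\tilde\rho}F(t)\|\le C_{K,m}\,re^{-0.96\Gamma|\tau|},\tag{15}$$

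where $F=(\varepsilon'-\varepsilon^0)q'-(\varepsilon-\varepsilon^0)q$. By (8), the homogeneous linear evolution has norm at most $C_1e^{\eta|t|}$. Fix $T_0$ with $2C_1\le e^{\eta T_0}$.

*Step 1: one subdivision.* We claim that there are $\delta>0$ and $M$, depending only on $W,E,\eta$, with the following property. Suppose a family of these solutions has diameter at most $\Delta$ at time $t$, with $\Delta$ sufficiently small, and $\|e^{\tilde\rho}F\|\le\delta\Delta$ on $[t-T_0,t]$. Then it splits into at most $M$ classes of diameter at most $e^{2\eta T_0}\Delta$ at time $t-T_0$.

Gronwall's inequality bounds the diameter throughout this interval by $C_2\Delta$, with $C_2$ independent of $\delta\le1$. We require $C_2\delta\le1$ and $C_2\Delta\le\delta$. Fix a member $q^0$ of the family, and divide the sites into three sets.

- Where $e^{\tilde\rho}\le\delta\Delta$, the cubic terms have weighted norm at most $C\delta\Delta$, by the energy bound.
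- Where $e^{\tilde\rho}\ge C_2\Delta/\delta$ and $|q_y^0|\le\delta$ throughout the interval, all members have amplitude at most $2\delta$. Differences of cubic terms contribute at most $12\delta^2C_2\Delta\le12\delta\Delta$.
- The remaining sites form a set $I$ of bounded cardinality. Indeed, $\sum_y\sup_{[t-T_0,t]}|q_y^0|^2\le C$ by the energy bound and the Sobolev inequality in time. Moreover, the sites with $\delta\Delta<e^{\tilde\rho}<C_2\Delta/\delta$ lie where $\tilde\rho$ decreases with slope at least $c_\eta$.

On $I$, the functions $\Delta^{-1}e^{\tilde\rho(y)}(q_y^3-(q_y^0)^3)$ are uniformly bounded and uniformly Lipschitz in time. We can therefore divide the family into a bounded number of classes within which these functions differ by at most $\delta$ in $\ell^2(I)$ at all times.

Within a class, the right-hand side of (15) has weighted norm at most $C\delta\Delta$, with $C$ independent of $\delta$. Duhamel's formula gives the diameter bound $C_1e^{\eta T_0}(1+CT_0\delta)\Delta$. This proves the claim for small $\delta$.

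*Step 2: iteration.* Put

$$\Delta(t)=r\left(C_3e^{-0.96\Gamma\tau}+e^{-2\Gamma Y-2\eta t}\right).$$

Then $\Delta(t-T_0)\ge e^{2\eta T_0}\Delta(t)$. For a large $C_3=C_3(K,m)$, the condition on $F$ holds at every step with $t\ge T_0$.

Start at the first multiple of $T_0$ with $\tau\ge40Y$. Since $\tilde\rho(y)\le\Gamma(20Y-0.9y_+)+3K$, estimate (11) bounds the weighted norm of every solution there by $Ce^{-15\Gamma Y}$. This is less than $\Delta(t)/2$ for large $Y$.

Iterating Step 1 back to time zero produces classes of diameter at most $Cre^{-0.96\Gamma\tau}$ for $0\le\tau\le2Y$. This controls the part $y\le10Y$ of (14), where $\Gamma y_+/2\le\tilde\rho(y)+K$. By (11), the part $y>10Y$ is at most $Ce^{-2.7\Gamma Y}$, which also suffices.

Repeat the construction with space and time reversed. Altogether we obtain at most $e^{C_4Y}$ classes, within each of which (14) holds. The constant $C_4$ does not depend on $m$ or $K$.

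*Step 3: counting.* Suppose an element of $\mathcal K$ has no partner in $\mathcal K$ satisfying properties 1–3. Then every realization in its class lies within $re^{-\sigma Y}$ of its own. Summing over cubes and classes, the realizations admitting such an element have probability at most

$$(2/r)^m\,e^{C_4Y}(2re^{-\sigma Y})^m=4^me^{(C_4-m\sigma)Y}.$$

This event is measurable: having a partner is a closed condition on $\mathcal K$, so the event is $\sigma$-compact. Choose $m>C_4/\sigma$ and apply the Borel–Cantelli lemma. ∎

### 4.2 Continuation to complex frequencies

Put $\mu_1=v\ln(4WN_0^2)$. By (3), $\mu_1\le1.01\Gamma v$.

**Lemma 5.** *Almost surely, every $\hat q_x$ continues meromorphically to the strip $0<\operatorname{Im}\omega<\mu_1$, and is $O(|\omega|^{-2})$ there as $|\operatorname{Re}\omega|\to\infty$.*

*Proof.* By stationarity it suffices to treat $x=0$. Take $f$ and $w$ from Lemma 4, with $\sigma$ to be chosen in Step 3.

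*Step 1: the source generating $w$ almost cancels.* Let $g=q'^3-q^3$. By (11) and (14),

$$|g_y(t)|\le CYre^{-1.3\Gamma(|y-\tau|+|\tau|)}\qquad(|\tau|\le2Y).\tag{16}$$

Let $\zeta(t)$ be a smooth cutoff with bounded derivatives, equal to one for $|\tau|\le2Y-1$ and zero for $|\tau|\ge2Y$. Then

$$(\partial_t^2+A)(\zeta w)=-\mathcal F,\qquad\mathcal F=\zeta(g+fq+fw)-2\dot\zeta\dot w-\ddot\zeta w.$$

On the rectangle $\mathcal R_0=\{|\operatorname{Re}\omega|\le2,\ |\operatorname{Im}\omega|\le0.1\Gamma v\}$, estimates (11), (14) and (16) give

$$\|e^{1.1\Gamma\min(y_+,Y)}\hat{\mathcal F}(\omega)\|\le CYr.\tag{17}$$

In this norm, $\zeta fw$ contributes $O(Yr^2)$, and the terms containing derivatives of $\zeta$ contribute $O(Yre^{-\Gamma Y/2})$.

By (3), (5) and (6), we have $|\varphi_y|\le Ce^{1.01\Gamma y_+}$, locally uniformly for $|\omega|\le6N_0$ and $\omega^2\notin\Sigma$. The sequence $(\varphi_y)_{y\le0}$ is likewise bounded in $\ell^2$. On $\partial\mathcal R_0$, for $y=Y$ and $y=Y+1$, we obtain

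$$|P_y\widehat{\zeta w}_y|\le C\sum_{x\le Y}|\varphi_x\hat{\mathcal F}_x|+C|\varphi_Y|\,\|1_{>Y}\hat{\mathcal F}\|\le CYr.$$

The function $P_y\widehat{\zeta w}_y$ is entire. By (5), it has at least $Y-1$ zeros in $[-\sqrt2,\sqrt2]$, a compact subset of the interior of $\mathcal R_0$. Map that interior to the unit disc and divide by the corresponding Blaschke factors. This improves the bound to $CYre^{-cY}$ on the disc

$$\mathcal D=\{|\omega-0.05i\Gamma v|\le0.01\Gamma v\}.$$

Here $c>0$ depends only on $\Gamma v$. Green's identity and (6) now give

$$\sum_{y\le Y}\varphi_y\hat{\mathcal F}_y=W^{-1}\left(\varphi_Y\widehat{\zeta w}_{Y+1}-\varphi_{Y+1}\widehat{\zeta w}_Y\right)=O(Yre^{-cY})\quad\text{on }\mathcal D.$$

*Step 2: an approximate continuation.* Discard the small terms noted after (17), and replace $\zeta fq$ by $fq$ at a cost $O(re^{-\Gamma Y})$. Inserting (13) and dividing by $|f|_\infty$ gives

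$$D_Y\hat q_0-B_Y=O(e^{(\sigma-c_1)Y})\quad\text{on }\mathcal D,\tag{18}$$

where

$$D_Y=\sum_{x\in S}\frac{f_x}{|f|_\infty}\varphi_x\psi_x,\qquad B_Y=-\frac1{|f|_\infty}\Bigg(\sum_{x\in S}f_x\varphi_xk_x+\sum_{y\le Y}\varphi_y\widehat{\zeta g}_y\Bigg).$$

The exponent $c_1>0$ is independent of $\sigma$ and $m$. Both functions are holomorphic in

$$\mathcal R_1=\{|\operatorname{Re}\omega|<5N_0,\ 0<\operatorname{Im}\omega<1.2\Gamma v\}.$$

By (16), $B_Y=O(Ye^{\sigma Y})$ locally uniformly there.

The functions $\varphi_x\psi_x=G(x,x)/G(0,0)$, $x\in S$, are almost surely linearly independent. To see this, expand a linear relation at $z=\infty$. It would force

$$\det\left[(A^j)(x,x)\right]_{0\le j<m,\ x\in S}=0.$$

This polynomial in $\varepsilon$ is nonzero, because its leading homogeneous part is a Vandermonde determinant.

Thus the $D_Y$ belong to a compact family of nonzero holomorphic functions. Let

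$$\mathcal R_2=\{|\operatorname{Re}\omega|\le4N_0,\ 0.01\Gamma v\le\operatorname{Im}\omega\le1.1\Gamma v\}.$$

Each $D_Y$ has a bounded number of zeros in a fixed neighbourhood of $\mathcal R_2$. After these zeros are divided out, its modulus has a uniform positive lower bound on $\mathcal R_2$.

*Step 3: passage to the limit.* The function $D_{Y+1}B_Y-D_YB_{Y+1}$ is $O(e^{(\sigma-c_1)Y})$ on $\mathcal D$, and $O(Ye^{\sigma Y})$ on compact subsets of $\mathcal R_1$. By the two-constants theorem it is $O(Ye^{(\sigma-c_2)Y})$ on $\mathcal R_2$. The exponent $c_2\in(0,c_1]$ is again independent of $\sigma$ and $m$. Choose $\sigma=c_2/2$.

Consider the rectangles obtained by moving the sides of $\mathcal R_2$ inwards by $s\in(0,0.01\Gamma v)$. The values of $s$ for which the boundary passes within $Y^{-2}$ of a zero of $D_Y$ have measure $O(Y^{-2})$. By the Borel–Cantelli lemma, one such boundary satisfies $|D_Y|\ge Y^{-C}$ for all large $Y$.

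On that boundary the successive differences of $B_Y/D_Y$ are summable, so $B_Y$ is uniformly bounded. By the maximum principle it is also bounded inside. Along a subsequence, $B_Y\to B$ and $D_Y\to D\not\equiv0$. Equation (18) gives $\hat q_0=B/D$ on $\mathcal D$. This proves the continuation for $|\operatorname{Re}\omega|<3.5N_0$.

Finally, for $|\operatorname{Re}\omega|\ge3N_0$, estimate (7) gives

$$|G(0,y)|\le C|\omega|^{-2}(8WN_0^2)^{-|y|}.$$

By (12), the series $-\sum_yG(0,y)\hat n_y$ converges up to height $\mu_1$ and is $O(|\omega|^{-2})$. By Green's identity it equals $\hat q_0$ when $\operatorname{Im}\omega$ is small. It therefore supplies the rest of the continuation. ∎

### 4.3 The poles of the continuation

A pole ties the arrival times $t_x$ to the decay of one particular linear solution. In a random lattice this is possible for at most one frequency, up to complex conjugation of $z$.

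**Lemma 6.** *The poles in Lemma 5 are nonrandom, independent of $x$, and simple. If $\omega_0$ is a pole, the only other possible pole is $-\bar\omega_0$.*

*Proof.* By (10) and (13),

$$e^{i\omega t_x}\,\hat q_0\circ\mathcal T^x=\psi_x\hat q_0+k_x.\tag{19}$$

Since $\psi_x\ne0$, the poles and their orders are $\mathcal T$-invariant, and hence nonrandom.

Put $L_x(\omega)=\ln|P_x|$ and $\lambda=\operatorname{Im}\omega$. By (6), $L_x+\ln|\psi_x|$ is harmonic and locally bounded, uniformly in $x$ and $\varepsilon$. Its derivatives are therefore locally bounded too.

Compare the leading Laurent coefficients in (19). By stationarity, the random variables $L_x-\lambda t_x$, $x\ge1$, form a tight family at each pole. At a multiple pole, the ratio of the next coefficient to the leading one shows that $\partial_\lambda L_x-t_x$ is also tight. Thus two poles $\omega_1,\omega_2$, or one multiple pole, give respectively a tight family

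$$\Theta_x=\frac{L_x(\omega_1)}{\lambda_1}-\frac{L_x(\omega_2)}{\lambda_2}\qquad\text{or}\qquad\Theta_x=L_x-\lambda\partial_\lambda L_x.$$

In both cases $\Theta_x$ is a continuous function of $\varepsilon_1,\dots,\varepsilon_{x-1}$. Multiplicativity of $\psi$ under shifts gives

$$|\Theta_{x+y}(\varepsilon)-\Theta_x(\varepsilon)-\Theta_y(\varepsilon_{x+\cdot})|\le C.\tag{20}$$

Choose $K$ with $\mathbb P(|\Theta_x|>K)\le1/3$ for all $x$. Let $j$ be the first index with $|\Theta_j|>2K+C$. As in Ottaviani's inequality, independence and (20) give

$$\tfrac23\,\mathbb P(j<x)\le\mathbb P(|\Theta_x|>K)\le\tfrac13.$$

Hence $\Theta_x$ is bounded in $x$ with probability at least $1/2$. Almost every realization has a dense forward orbit under shifts. By (20) and continuity, $\Theta_x$ is therefore bounded for every realization.

Take $\varepsilon_x\equiv a\in[1/2,3/2]$. Then $L_x/x$ converges, together with its derivatives, to

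$$\gamma_a(\omega)=\frac1\pi\int_0^\pi\ln|W(a-\omega^2)+2-2\cos k|\,dk.$$

We conclude that $\gamma_a(\omega_1)/\lambda_1=\gamma_a(\omega_2)/\lambda_2$, or respectively $\gamma_a=\lambda\partial_\lambda\gamma_a$. By real analyticity in $a$, the identity extends to all $a\ge1/2$. As $a\to\infty$,

$$\gamma_a(\omega)=\ln(Wa)+\frac{2/W-\operatorname{Re}\omega^2}{a}+O(a^{-2}).$$

The second identity is therefore impossible. The first forces $\lambda_1=\lambda_2$ and $\operatorname{Re}\omega_1^2=\operatorname{Re}\omega_2^2$, so $\omega_2\in\{\omega_1,-\bar\omega_1\}$. ∎

## 5 Non-existence of travelling packets

Apart from one possible exponential mode, the front of the packet has now been shown to decay unusually fast. We select a site where a weighted amplitude is almost maximal (Section 5.1), prove a Carleman-type estimate there (Section 5.2), and compare it with the equations of motion (Section 5.3).

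### 5.1 Choice of a frequency and a site

The function $\gamma(\omega)=\mathbb E\ln|\varphi_1(\omega)|$ is continuous for $\operatorname{Im}\omega>0$. Choose $\mu$, different from the height of any pole, such that

$$\ln[W(N_0^2+4)]<\mu/v<\ln[W(4N_0^2-3)].$$

By (7), there is $N\in[N_0,2N_0]$ for which $\omega_*=N+i\mu$ satisfies $\gamma(\omega_*)=\mu/v$. Define

$$\|F\|_*^2=\frac1{2\pi}\int|F(\xi+i\mu)|^2d\xi,\qquad J_y=|\varphi_y(\omega_*)|\,\|\hat n_y\|_*.$$

The ergodic theorem and (12) give $J_y\le Ce^{o(|y|)}$.

Call $y$ good if $\|\hat n_y\|_*>0$ and

$$\|\hat q_y\|_*+\|\hat q_{y+1}\|_*\le K\|\hat n_y\|_*.\tag{21}$$

These norms are finite by Lemma 5, and the condition is stationary by (10). Fix $K$ so that good sites have positive density.

Given $Y\ge2$, use every $Y$-th good site to divide the lattice into closed blocks. Let $M_j>0$ be the maximum of $J_y$ in block $j$. There is a block with $M_{j\pm1}\le2M_j$. Otherwise the maxima would keep doubling in one direction, which is impossible because block $j$ lies at distance $O(|j|)$.

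Move the origin to a maximizing site of this block, and renormalize $\varphi_0=1$. We obtain good sites $y_-\le-Y$ and $y_+\ge Y$ such that

$$J_y\le2J_0\quad(y_-\le y\le y_+),\qquad J_0>0.\tag{22}$$

In this section $y_\pm$ denote these two endpoints.

### 5.2 A weighted estimate

On the line $\omega=\xi+i\mu$, set

$$\chi(\xi)=\left(\frac{\xi^2-N^2}{\xi^2+N^2}\right)^2.$$

**Lemma 7.** *If $Y$ is sufficiently large, then $\|\chi\hat q_0\|_*\le CN^{-2}J_0$, with $C$ absolute.*

*Proof.* Define

$$\kappa_y=\begin{cases}WP_y1_{y>0},&|\xi|\le N,\\-G(0,y),&|\xi|>N.\end{cases}$$

In both cases $(A-\omega^2)\kappa=-\delta_0$. The equation $(A-\omega^2)\hat q=-\hat n$ persists under continuation, so Green's identity gives

$$\hat q_0=\sum_{y_-<y\le y_+}\kappa_y\hat n_y+W^{-1}\left[\kappa_{y+1}\hat q_y-\kappa_y\hat q_{y+1}\right]_{y=y_-}^{y=y_+}.\tag{23}$$

Put $\vartheta=1-\sqrt\chi/16$. We claim that, with an absolute constant,

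$$|\kappa_y|\le CN^{-2}|\varphi_y(\omega_*)|\,\vartheta^{|y|}.\tag{24}$$

For $s\in\Sigma$,

$$|\omega^2-s|^2-|\omega_*^2-s|^2=(\xi^2-N^2)(\xi^2+N^2+2\mu^2-2s).$$

The last factor is at least $(\xi^2+N^2)/2$, and both moduli are at most $2(\xi^2+N^2)$. The ratio of the smaller modulus to the larger is therefore at most $\vartheta$.

Since the zeros of $P_y$ lie in $\Sigma$, we get $|P_y(\omega^2)/P_y(\omega_*^2)|\le\vartheta^{y-1}$ for $|\xi|\le N$. For $|\xi|\ge N$ the reciprocal satisfies this bound. Moreover, for $|z|\ge100$, (5) gives

$$W|z|\,|P_y|\asymp|\varphi_y|\qquad(y\ge1)\tag{25}$$

with absolute constants. Using (25) at $\omega_*$ proves (24) for $|\xi|\le N$.

For $|\xi|>N$ and $y<0$, apply (25) with the origin at $y$. It gives $|\varphi_y(\omega)/\varphi_y(\omega_*)|\le C\vartheta^{|y|}$, and (24) follows from $G(0,y)=G(0,0)\varphi_y$. For $|\xi|>N$ and $y\ge0$, it suffices to note that $|G(0,y)|\le2N^{-2}$ and $|\varphi_y(\omega_*)|\ge2^y$.

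Finally, $\chi\vartheta^{|y|}\le C(1+|y|)^{-2}$. Multiplying (23) by $\chi$ and using (21), (22) and (24) gives

$$\|\chi\hat q_0\|_*\le CN^{-2}J_0+C(W,N)KY^{-2}J_0.$$

Since $K$ was fixed before $Y$, the last term is at most $N^{-2}J_0$ for large $Y$. ∎

### 5.3 Proof of Theorem 1

All constants in this subsection are absolute. Write

$$[u]=\|e^{-\mu t/3}u\|_{L^6},\qquad\beta=[q_0].$$

By Plancherel's theorem, $\beta^3=J_0>0$. Equations (7) and (22) give $[q_{\pm1}]\le W\beta$. Since $|q_0|\le2\sqrt E$, equation (1) then gives $[\ddot q_0]\le8E\beta$. The inequality

$$|\dot q_0(t)|\le|q_0(t+1)-q_0(t)|+\int_t^{t+1}|\ddot q_0|$$

yields $[\dot q_0]\le CE\beta$.

Multiplication by $\chi$ on the line $\operatorname{Im}\omega=\mu$ corresponds to the operator

$$\mathcal Mu=u+4N^{-2}\,k_N*(\partial_t-\mu)^2u,\qquad k_N(t)=\tfrac N4(1+N|t|)e^{-N|t|+\mu t}.$$

Put $Q=\mathcal Mq_0$. As $\mu\le1$ and $N\ge10$, convolution with $k_N$ is bounded both in $[\,\cdot\,]$ and in the supremum norm. Hence $[Q-q_0]\le CEN^{-2}\beta$ and $|Q-q_0|\le CE^{3/2}N^{-2}$. For large $C_0$,

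$$[Q]\ge\beta/2,\qquad|Q|\le M:=3\sqrt E.\tag{26}$$

Move the contour in the inverse Fourier transform of $\hat q_0$ up to height $\mu$, and apply $\mathcal M$. Lemmas 5–7 give

$$Q=\Pi+R,\qquad\alpha:=\|e^{-\mu t}R\|_{L^2}\le CN^{-2}\beta^3.\tag{27}$$

Here $\Pi$ is the contribution of the poles. Either it is zero, or

$$\Pi(t)=e^{\lambda t}b(t),\qquad b(t)=B\cos(\xi_0t+\theta_0)\not\equiv0,\qquad0.9\mu\le\lambda<\mu.$$

The lower bound on $\lambda$ follows from (12).

We claim that

$$[\min(M,|\Pi|)]^3\le CM^2\alpha.\tag{28}$$

For $I=[t_1,t_1+1/\lambda]$, let $b_I=\max_I|b|$. Then $|b|\ge cb_I$ on a subset of $I$ of measure at least $c/\lambda$, and

$$|b(t)|\le Cb_I(1+\lambda|t-t_1|)\qquad(t\in\mathbb R).$$

For $|\xi_0|\ge\lambda$, these facts follow directly from the form of $b$, and $b_I\asymp|B|$. For $|\xi_0|\le\lambda$, rescale $I$ to unit length and use compactness of the normalized solutions of $b''+(\xi_0/\lambda)^2b=0$.

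By continuity, we can choose $t_1$ with $ce^{\lambda t_1}b_I=2M$. By (26), $|R|\ge M$ on the above subset of $I$, so

$$\alpha^2\ge c'M^2e^{-2\mu t_1}/\lambda.$$

On the other hand, splitting the integral at $t_1$ gives

$$[\min(M,|\Pi|)]^6\le M^6e^{-2\mu t_1}\left(\frac1{2\mu}+C\int_0^\infty(1+\lambda s)^6e^{-(6\lambda-2\mu)s}ds\right)\le\frac{CM^6e^{-2\mu t_1}}\lambda.$$

These two inequalities prove (28).

We also have $[\min(M,|R|)]^3\le M^2\alpha$ and $|Q|\le\min(M,|\Pi|)+\min(M,|R|)$. Combining these with (26)–(28) gives

$$\beta^3\le8[Q]^3\le CM^2\alpha\le\frac{CE}{N^2}\beta^3\le\frac C{C_0}\beta^3.$$

For a sufficiently large absolute constant $C_0$, this contradicts $\beta>0$. No stationary travelling packet exists. Lemma 2 now gives (2), and the statement about $m_2$ follows as in Section 2.1. ∎

## 6 Summary and Conclusions

We proved that energy has zero asymptotic speed in the one-dimensional DKG model whenever $H\le E$ and $W\ge W_0E^{100}$. In particular, $m_2(t)=o(t^2)$. The nonlinearity and coupling are fixed as $t\to\infty$, and one set of disorder realizations of full probability serves for all initial conditions in this energy range.

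The theorem thus excludes ballistic motion even for a packet that stays concentrated and chaotic forever. Lemma 4 shows why chaos does not help such a packet. Its trajectories fall into only exponentially many classes, at a rate independent of the number of disorder values being varied. This is too few to keep the packet free of radiation in almost every realization.

### 6.1 Outlook

The proof uses compactness and gives no rate for the decay of $m_2/t^2$. It does not establish subdiffusion or a decay law for the finite time Lyapunov exponent.

The condition on $W$ has not been optimized, and it excludes the values $W\le5$ used in the one-dimensional simulations of Senyange [2021]. We need it so that the spatial decay rates at all relevant frequencies are close to $\ln W$. Removing this condition and treating the two-dimensional model remain open.
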